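\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Exponential order of individual Betti numbers]{Patchworking critical points and the exponential order of the Betti numbers of real algebraic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how large a single Betti number $b_i$ of a smooth real hypersurface of degree $d$ in $\PP^n$ can be when $n$ and $d$ are large. We show that its exponential order in $n$ is governed by a concave function of $i/n$, and that the same function governs the number of critical points of index $i$ of a real polynomial.

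We then describe a recursive construction of polynomials with many real critical points of low index. It determines this function on an interval containing $[2/11,9/11]$. In that range $b_i$ can exceed $((1-\eps)d)^n$, so that the Smith--Thom inequality is sharp for $b_i$ alone up to a subexponential factor. For $i/n$ bounded away from $1/2$, the corresponding Hodge number is exponentially smaller. We also prove that combinatorial patchworking, with arbitrary triangulations, loses an exponential factor when $i/n$ stays below a constant less than $1/3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{SecIntro}

This article is concerned with a basic question in the topology of real algebraic varieties: how large can one given Betti number of a real projective hypersurface be? Homology is taken with coefficients in $\Z_2$. Let $B^n_i(d)$ be the maximum of $b_i(\R X)$ over all smooth real hypersurfaces $X\subset\PP^n$ of degree $d$. F.~Bihan \cite{Bi2} proved that the limit
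\[
\beta^n_i=\lim_{d\to\infty}B^n_i(d)/d^n
\]
exists. The Smith--Thom inequality
\begin{equation}\label{EqSmith}
\sum_i b_i(\R X)\le\sum_i b_i(\C X)=d^n+\mathcal O(d^{n-1})
\end{equation}
gives $\beta^n_i\le1$, but it does not say in which degrees the homology of $\R X$ can lie.

The usual point of comparison is the Hodge number $h^{i,n-1-i}(\C X)=a^n_id^n+\mathcal O(d^{n-1})$. Here $n!\,a^n_i$ is an Eulerian number (see \cite[Section 5.1]{Ar}). Equivalently, $a^n_i=\Pr(i\le S_n<i+1)$, where $S_n$ is a sum of $n$ independent random variables, uniform on $[0,1]$. The inequality $\sinh(\theta/2)/(\theta/2)\le e^{\theta^2/24}$ yields
\begin{equation}\label{EqTail}
\Pr(S_n\le n/2-u)\le e^{-6u^2/n}\qquad(u\ge0).
\end{equation}
Thus $a^n_i$ is exponentially small in $n$ when $i/n$ stays away from $1/2$.

I.~Itenberg and O.~Viro \cite{IV} used Viro's patchworking method \cite{Vi} to show that $\beta^n_i\ge a^n_i$. They also showed that primitive combinatorial patchworking can do no better asymptotically; the exact form of this bound is due to A.~Renaudineau and K.~Shaw \cite{RS}. Perturbing double hypersurfaces, Bihan \cite{Bi1,Bi2} went beyond the Hodge numbers for surfaces and proved that $\beta^n_0\ge2^{1-n}$. E.~Brugall\'e \cite{Br} obtained $\beta^3_0\ge3/8$ and $\beta^3_1\ge3/4$. Starting from Brugall\'e's surfaces, C.~Arnal \cite{Ar} proved that $\beta^n_i>a^n_i$ for all $n\ge3$ and all $i$. He also built families whose Betti numbers follow Gaussian laws of variance $n/8$ or $3n/40$, whereas the Hodge numbers have variance about $n/12$. The homology of these families is still concentrated in the degrees $n/2+\mathcal O(\sqrt n)$.

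For $i$ close to $\alpha n$ with $\alpha\neq1/2$, an exponential factor thus separates the Hodge number from the Smith--Thom bound. Our main result says that, for more than three fifths of the indices, the Smith--Thom bound gives the correct order. Set
\[
\alpha_0=\frac14-\frac{\log3}{16}=0.1813\ldots<\frac2{11}.
\]

\begin{thm}\label{ThmMain}
For every $\eps\in(0,1)$ there exists $N$ with the following property. For all $n,d\ge N$ and every integer $i$ with $\alpha_0n\le i\le(1-\alpha_0)n$, there is a smooth real hypersurface $X\subset\PP^n$ of degree $d$ such that
\[
b_i(\R X)\ge\big((1-\eps)d\big)^n .
\]
In particular, $\beta^n_i=e^{-o(n)}$ uniformly in this range.
\end{thm}

For example, if $i=\lfloor n/5\rfloor$ and $n$ is large, then $\beta^n_i>1.7^n\,a^n_i$.

The proof goes through critical points. For a smooth function $f$, let $c_i(f)$ be the number of its nondegenerate critical points of index $i$. Define
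\[
\gamma^n_i=\sup\big\{c_i(f)/d^n \;:\; d\ge1,\ f\in\R[x_1,\dots,x_n],\ \deg f\le d\big\}.
\]
By B\'ezout's theorem, $\gamma^n_i\le1$. Morse theory bounds Betti numbers by numbers of critical points, and our second result shows that this bound loses nothing on the exponential scale.

\begin{thm}\label{ThmRate}
For rational $\alpha\in[0,1]$, put $\rho(\alpha)=\sup\{\frac1n\log\gamma^n_i: i=\alpha n\}$. The function $\rho$ is concave and satisfies $\rho(\alpha)=\rho(1-\alpha)$, and it extends continuously to $(0,1)$. If $i_n/n\to\alpha\in(0,1)$, then
\[
\lim_{n\to\infty}\frac1n\log\beta^n_{i_n}=\rho(\alpha).
\]
\end{thm}

The advantage of critical points is that they are not subject to Poincar\'e duality. The homology of a closed manifold of dimension $j$ has average degree $j/2$, while the critical points of a function on it may have a much smaller average index. We exploit this in a recursive construction. Call a polynomial $P(t)=\sum p_it^i$ with nonnegative coefficients \emph{$n$-admissible} if there are real polynomials $f_d$ in $n$ variables, with $\deg f_d\le d$, such that $\liminf_{d\to\infty}c_i(f_d)/d^n\ge p_i$ for every $i$.

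\begin{thm}[Doubling Theorem]\label{ThmDoubling}
Let $n\ge1$ and $R_0=P_0=1$. For $k=1,\dots,n-1$, let $R_k$ and $P_k$ be $k$-admissible. Then
\begin{equation}\label{EqDoubling}
\sum_{k+l+m=n-1}\frac{R_k\,R_l\,P_m}{(k+l+1)\,2^{k+l+1}}
\end{equation}
is $n$-admissible.
\end{thm}

Arnal \cite[Section 7]{Ar} asks for combinatorial counterparts of his constructions. Our last result shows that Theorem \ref{ThmMain} has none. A \emph{$T$-hypersurface} is a hypersurface obtained by combinatorial patchworking from a convex triangulation, which need not be primitive.

\begin{thm}\label{ThmT}
If $n\ge3i+8$, then every $T$-hypersurface $X\subset\PP^n$ of degree $d$ satisfies
\[
b_i(\R X)\le\frac n2\exp\Big(-\frac{3(n-3i-8)^2}{8n}\Big)\,d^n+\mathcal O(d^{n-1}).
\]
\end{thm}

Earlier bounds for non-primitive triangulations are due to Itenberg and E.~Shustin \cite{IS} and, for triangulations dilated by a factor $2$, to A.~Demory \cite{De}.

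These results do not settle the whole problem. We do not determine $\rho$ on $[0,\alpha_0)$, which includes the case of connected components. We have no estimate for the factor $e^{-o(n)}$, and our hypersurfaces are not claimed to be asymptotically maximal.

Several of our tools are adapted from earlier work. Perturbing a square along a staircase mixed subdivision is the idea of Bihan's construction \cite{Bi2}, which we transfer from homology to critical points. Hypersurfaces built in layers appear in \cite{IV} and \cite{Ar}. Patchworking of critical points is due to Shustin \cite{Sh}. Obtaining many critical points on one level from a sum of polynomials in separate variables is the principle of S.~Chmutov's nodal hypersurfaces (see \cite{AGV,Ch}).

The article is organized as follows. Section \ref{SecPrelim} collects three elementary lemmas. Section \ref{SecConstruction} contains the construction and the proof of the Doubling Theorem. In Section \ref{SecBetti} we pass from critical points to Betti numbers and prove Theorem \ref{ThmRate}. Theorems \ref{ThmMain} and \ref{ThmT} are proved in Section \ref{SecLarge}. Numerical values are given in Section \ref{SecExplicit}, and open questions in Section \ref{SecConclusion}.

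\section{Patchworking critical points}\label{SecPrelim}

From now on, ``critical point'' means real nondegenerate critical point. We write $C(f)=\sum_ic_i(f)t^i$, and we compare polynomials in $t$ coefficient by coefficient.

A critical point persists, with its index, under a $C^2$-small perturbation. Each construction below keeps track of finitely many points, so that one small value of a parameter serves for all of them. We also need persistence with two scales.

\begin{lemma}\label{LemScales}
Suppose that $f_s(x)\to f(x)$ and $g_s(x,y)\to g(x,y)$ in the $C^2$ sense near $(x^0,y^0)$ as $s\to0$, and that $\kappa_s>0$ tends to $0$. Let $x^0$ be a critical point of $f$ of index $i$, and let $y^0$ be a critical point of $g(x^0,\cdot)$ of index $j$. Then, for small $s$, the function $f_s+\kappa_sg_s$ has a critical point of index $i+j$, which tends to $(x^0,y^0)$.
\end{lemma}

\begin{proof}
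The map $(\nabla f_s+\kappa_s\partial_xg_s,\ \partial_yg_s)$ converges in the $C^1$ sense to $(\nabla f,\partial_yg)$. The latter vanishes at $(x^0,y^0)$, where its Jacobian matrix is block triangular with invertible diagonal blocks $A=\nabla^2f$ and $B=\partial_y^2g$. Hence the gradient of $f_s+\kappa_sg_s$ has a zero tending to $(x^0,y^0)$. Multiplying the Hessian at that zero on both sides by $\operatorname{diag}(I,\kappa_s^{-1/2}I)$ gives a matrix that tends to $\operatorname{diag}(A,B)$.
\end{proof}

Let $T_m$ be the Chebyshev polynomial of degree $m$. The map
\[
\mathbf T_m(x_1,\dots,x_n)=(T_m(x_1),\dots,T_m(x_n))
\]
is a trivial covering with $m^n$ sheets over the open cube $(-1,1)^n$.

\begin{lemma}\label{LemReplicate}
\begin{enumerate}
\item If $f$ has degree at most $d$ in $n$ variables, then for each $m\geq1$ there is a polynomial $\tilde f$ of degree at most $md$ with $C(\tilde f)\ge m^nC(f)$.
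\item The polynomial $(1+t)/2$ is $1$-admissible. The product of an $n$-admissible polynomial and an $n'$-admissible polynomial is $(n+n')$-admissible.
\item We have $\gamma^{n+n'}_{i+i'}\ge\gamma^n_i\gamma^{n'}_{i'}$, and $\gamma^n_i\ge2^{-n}$ for $0\le i\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), rescale the variables so that the critical points lie in the open cube, and compose with $\mathbf T_m$. For (2), use $T_d$ and the identity $C(f(x)+g(y))=C(f)C(g)$. For (3), use the same identity after making the two degree bounds equal by means of (1).
\end{proof}

The last lemma prescribes the behaviour of a polynomial on all members of a coordinate flag at once.

\begin{lemma}\label{LemFlag}
\begin{enumerate}
\item For $k=0,\dots,m$, let $h_k$ be a polynomial of degree less than $e$ in $x_0,\dots,x_{k-1}$. There is a form $a(x_0,\dots,x_m)$ of degree $e$ such that, for each $k$, the polynomial $a(x_0,\dots,x_{k-1},1,0,\dots,0)$ is a positive multiple of an arbitrarily small perturbation of $h_k$.
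\item Let $1\le n\le d$. For $k=1,\dots,m$, let $h_k$ be a polynomial of degree at most $d-n$ in $x_1,\dots,x_k$. There is a polynomial $f(x_1,\dots,x_m)$ of degree at most $d$ whose restrictions $f_k=f(x_1,\dots,x_k,0,\dots,0)$ have the following properties. For $k\geq0$, the difference $f-f_k$ lies in the ideal $(x_{k+1}^n,\dots,x_m^n)$. For $k\ge1$ and every $i$, the polynomial $f_k$ has at least $c_i(h_k)$ critical points of index $i$ with $x_k>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $a=\sum_k\theta^kx_k^e\,h_k(x_0/x_k,\dots,x_{k-1}/x_k)$ with $\theta$ large. The $l$-th term is divisible by $x_l$, so only the terms with $l\le k$ survive in the $k$-th restriction. Divided by $\theta^k$, this restriction tends to $h_k$.

For (2), put $\tilde h_k=(x_k/M)^nh_k(x_1,\dots,x_{k-1},x_k-M)$. In the coordinates $(x_1,\dots,x_{k-1},x_k-M)$ it tends to $h_k$ as $M\to+\infty$. So it has the required critical points for large $M$. Fix such an $M$ and take $f=\sum_k\theta^k\tilde h_k$ with $\theta$ large. Then $\theta^{-k}f_k$ is close to $\tilde h_k$.
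\end{proof}

\section{The construction}\label{SecConstruction}

Subsection \ref{SubPlane} provides the starting point of the recursion. The Doubling Theorem is then proved in three steps. We construct a quotient of two polynomials, next a hypersurface whose sheets are close to graphs of such quotients, and finally a perturbation of the square of an equation of such a hypersurface.

\subsection{Polynomials in two variables}\label{SubPlane}

Shustin \cite{Sh} used patchworking to prescribe the numbers of minima, saddles and maxima of a polynomial in two variables. We give a direct proof of the case that we need.

\begin{lemma}\label{LemPlane}
The polynomial $(1+t)/2$ is $2$-admissible.
\end{lemma}

\begin{proof}
We construct a polynomial of degree at most $d$ with $d^2/2-\mathcal O(d)$ maxima and $d^2/2-\mathcal O(d)$ saddles. Its opposite proves the lemma.

\emph{Trinomials.} Let $v_0,v_1,v_2$ be the vertices of a primitive lattice triangle. Write $0=\sum\lambda_jv_j$ with $\sum\lambda_j=1$, and assume that no $\lambda_j$ vanishes. On $(\R^*)^2$, the gradient of $g=\sum x^{v_j}$ vanishes exactly where $x^{v_j}=\lambda_jg(x)$ for all $j$. As the triangle is primitive, there is exactly one such point. In logarithmic coordinates, the Hessian there is $g(x)\sum\lambda_j\langle v_j,\cdot\rangle^2$. The form $\sum\lambda_j\langle v_j,\cdot\rangle^2$ is the restriction of $\sum\lambda_ju_j^2$ to the orthogonal complement of the positive vector $(1,1,1)$. It is therefore nondegenerate, and its index is the number of negative $\lambda_j$.

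If exactly one $\lambda_j$ is negative, we get a saddle. If $\lambda_1,\lambda_2<0$, we call $v_0$ the \emph{source} of the triangle. This happens precisely when $(1+\delta)v_0$ is interior to the triangle for small $\delta>0$. The critical point is then a maximum provided that $g(x)>0$. This holds if $v_0\in2\Z^2$, because $\lambda_0g(x)=x^{v_0}$. It also holds if $v_0+v_1+v_2\in2\Z^2$, because $\lambda_0\lambda_1\lambda_2\,g(x)^3=x^{v_0+v_1+v_2}$.

\emph{A convex triangulation.} For odd $q\geq1$, choose by induction on $q$ strictly convex functions $\nu_q:\Z\to\R$ whose slopes $\sigma_q(p)=\nu_q(p+1)-\nu_q(p)$ satisfy
\[
\sigma_q(p)<\sigma_{q+2}(p-2)<\sigma_{q+2}(p-1)<\sigma_q(p+1)\qquad\text{for all even }p .
\]
In the triangle $p,q\ge0$, $p+q\le d$, give each lattice point with $q$ odd the height $\nu(p,q)=\nu_q(p)+Mq^2$, with $M$ large. In the induced subdivision, an edge of one odd row is joined to the vertex of a neighbouring odd row whose two slopes enclose its own slope. Consequently, apart from $\mathcal O(d)$ points near the boundary, each lattice point $v=(p,q)$ with $q$ even is the midpoint of the common edge of two triangles, and these pairs of triangles do not overlap. Give each such $v$ a height slightly below the lower convex hull. Its two triangles are then replaced by four primitive triangles. The neighbours of $v$, in cyclic order, are
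\[
v\pm(1,-1),\qquad v\pm(0,1),\qquad v\pm(-1,1),\qquad v\pm(-2,1),
\]
with the sign $+$ if $p$ is even and the sign $-$ if $p$ is odd. We keep the $d^2-\mathcal O(d)$ triangles of this kind that do not meet the axes. None of their edges has positive slope, so no $\lambda_j$ vanishes.

If $p$ is odd, the vertices of each of the four triangles around $v$ add up to a point of $2\Z^2$. If $p$ is even, then $v\in2\Z^2$, and no other vertex can be the source of one of these triangles. Indeed, $v+(1,-1)$ is the rightmost point of their union, and the other three neighbours are topmost points. Hence every triangle with a source gives a maximum. All but $\mathcal O(d)$ lattice points are the source of exactly one triangle, and none is the source of two. So $d^2/2+\mathcal O(d)$ triangles give maxima, and the others give saddles.

Finally, consider $\sum_vs^{\nu(v)}x^v$. For each triangle, a positive rescaling of the variables and of the polynomial makes it converge to the corresponding trinomial as $s\to0^+$. Different triangles require different rescalings of the variables. Hence, for small $s$, the critical points found above persist and are distinct.
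\end{proof}

\subsection{Quotients}

Let $R_0=1,R_1,\dots,R_j$ be admissible in dimensions $0,1,\dots,j$, and put
\begin{equation}\label{EqQ}
Q_j=\frac1{j+1}\sum_{k=0}^jR_kR_{j-k}.
\end{equation}

\begin{lemma}\label{LemQuotient}
There are polynomials $u_e,w_e$ of degree at most $e$ in $j$ variables such that, on the set $\{u_ew_e\ne0\}$,
\[
C(u_e/w_e)\ge(j+1)\,Q_j\,e^j-o(e^j)\qquad(e\to\infty).
\]
\end{lemma}

\begin{proof}
For $j=0$, take $u_e=w_e=1$. Let $j\geq1$. For forms $a,b$ of degree $e$ in $x_0,\dots,x_j$, write
\[
a_k=a(y_0,\dots,y_{k-1},1,0,\dots,0),\qquad b_k=b(0,\dots,0,1,y_{k+1},\dots,y_j).
\]
By Lemma \ref{LemFlag}(1), applied for $b$ with the variables in reverse order, we can arrange that
\[
C(a_k)\ge R_ke^k-o(e^k),\qquad C(-b_k)\ge R_{j-k}e^{j-k}-o(e^{j-k})
\]
for all $k$. By adding large constants to the prescribed polynomials, we also make $a_k$ and $b_k$ positive at the critical points counted here.

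For $s>0$, consider the rational function
\[
\psi_s=\frac{a(x_0,\dots,x_j)}{b(x_0,s^{-1}x_1,\dots,s^{-j}x_j)}
\]
on $\R\PP^j$. Fix $k$, and use the chart given by $x_i=y_i$ for $i<k$, $x_k=1$, and $x_i=s^{i-k}y_i$ for $i>k$. In this chart,
\[
s^{-ke}\psi_s=\frac{a(y_0,\dots,y_{k-1},1,sy_{k+1},\dots,s^{j-k}y_j)}{b(s^ky_0,\dots,sy_{k-1},1,y_{k+1},\dots,y_j)}\longrightarrow\frac{a_k}{b_k}\qquad(s\to0).
\]
The numerator and the denominator of the limit involve disjoint sets of variables. At a pair of the chosen critical points, its Hessian is block diagonal, and the blocks are positive multiples of the Hessians of $a_k$ and $-b_k$. So the $k$-th chart contributes at least $R_kR_{j-k}e^j-o(e^j)$ to $C(\psi_s)$ for small $s$.

If $k<k'$, then $x_{k'}/x_k\to0$ at the points found in the $k$-th chart, while $x_k/x_{k'}$ stays bounded at those found in the $k'$-th chart. The points are therefore distinct. Fix a small $s$ and an affine chart containing all of them, and let $u_e$ and $w_e$ be the numerator and the denominator of $\psi_s$ in that chart.
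\end{proof}

\subsection{A height function on a hypersurface}

Let $H(y,z)$ be a polynomial, with $y\in\R^j$ and $z\in\R$. Near a point where $H=0$ and $\partial_zH\ne0$, the zero set of $H$ is a graph $z=z(y)$. We denote by $C_z(H)$ the polynomial that counts, by index, the critical points of the coordinate $z$ on this part of the zero set. These points persist under small perturbations of $H$. For $j=0$ they are the simple real roots of $H$.

\begin{lemma}\label{LemHeight}
There are polynomials $H_K(y,z)$ of degree at most $K$ such that
\[
C_z(H_K)\ge Q_jK^{j+1}-o(K^{j+1})\qquad(K\to\infty).
\]
\end{lemma}

\begin{proof}
Put $L=\lfloor\sqrt K\rfloor$, and $e_l=L\lfloor(K-l)/L\rfloor$ for $l=0,\dots,K$. With $u_0=w_0=1$, define
\[
g_l=u_{e_l},\quad -w_{e_l},\quad -u_{e_l},\quad w_{e_l}\qquad\text{for } l\equiv0,1,2,3\pmod4\text{ respectively}.
\]
The polynomial $H=\sum_ls^{l(l-1)/2}g_l(y)z^l$ has degree at most $K$. For $l<K$, the substitution $z=s^{-l}\zeta$ gives
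\[
s^{l(l+1)/2}\zeta^{-l}H=\sum_ps^{(p-l)(p-l-1)/2}g_p\,\zeta^{p-l}\longrightarrow g_l+g_{l+1}\zeta\qquad(s\to0^+),
\]
locally uniformly with all derivatives on $\{\zeta\ne0\}$. Near any point $y$ where $g_lg_{l+1}\ne0$, the zero set of $H$ thus contains a graph along which $\partial_zH\neq0$, and on which $s^lz$ converges in the $C^2$ sense to $-g_l/g_{l+1}$.

Suppose that $e_l=e_{l+1}=e$. Then $-g_l/g_{l+1}$ equals $u_e/w_e$ if $l$ is even, and $-w_e/u_e$ if $l$ is odd. The map $\xi\mapsto-1/\xi$ has positive derivative, so these two functions have the same critical points \emph{with the same indices}. Hence each such $l$ contributes all the critical points of Lemma \ref{LemQuotient}. Points coming from different values of $l$ are distinct for small $s$, since $|z|$ has order $s^{-l}$ at these points.

The condition $e_l=e_{l+1}$ fails for $\mathcal O(\sqrt K)$ values of $l$, and $e_l=K-l+\mathcal O(\sqrt K)$. So the sum of $e_l^j$ over the remaining values is $K^{j+1}/(j+1)+o(K^{j+1})$, and the lemma follows.
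\end{proof}

\subsection{Perturbing a square}

\begin{proof}[Proof of Theorem \ref{ThmDoubling}]
With the notation \eqref{EqQ}, the polynomial \eqref{EqDoubling} is
\[
\sum_{j+m=n-1}2^{-j-1}Q_jP_m .
\]
Let $d$ be large and put $K=\lfloor d/2\rfloor$. We use coordinates $x_1,\dots,x_{n-1},z$ on $\R^n$.

Lemma \ref{LemFlag}(2) gives a polynomial $f(x_1,\dots,x_{n-1})$ of degree at most $d$ whose restrictions satisfy $C(f_m)\ge P_md^m-o(d^m)$. For $m\geq1$ we count only critical points with $x_m>0$. Next, apply Lemma \ref{LemFlag}(1) to the variables $z,x_{n-1},\dots,x_0$, in this order, with $h_0=0$ and the polynomials $H_{K-1}$ of Lemma \ref{LemHeight}. It gives a form $G(x_0,\dots,x_{n-1},z)$ of degree $K$ such that, whenever $j+m=n-1$, the polynomial
\[
G_m=G(0,\dots,0,1,x_{m+1},\dots,x_{n-1},z)
\]
satisfies $C_z(G_m)\ge Q_jK^{j+1}-o(K^{j+1})$. For $s>0$, put
\[
G^s=G(1,s^{-1}x_1,\dots,s^{-(n-1)}x_{n-1},z),\qquad \phi^s=f+s^{n-1/2}z .
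\]
We first look for critical points of $\phi^s$ on the smooth part of $\{G^s=0\}$.

Fix $m\in\{0,\dots,n-1\}$. Set $y_0=1$, and use the chart
\[
x_i=y_i\ \ (i\le m),\qquad x_i=s^{i-m}y_my_i\ \ (i>m),\qquad z=s^{-m}y_m\zeta,
\]
defined for $y_m>0$. Write $y'=(y_1,\dots,y_m)$ and $y''=(y_{m+1},\dots,y_{n-1})$. By homogeneity,
\[
(s^m/y_m)^K\,G^s=G\Big(\frac{s^my_0}{y_m},\dots,\frac{sy_{m-1}}{y_m},1,y'',\zeta\Big)\longrightarrow G_m(y'',\zeta)\qquad(s\to0).
\]
Take one of the chosen critical points of $f_m$ and one of the points counted by $C_z(G_m)$. Near the second point, $\{G_m=0\}$ is a graph $\zeta=\zeta_0(y'')$. Near the pair, $\{G^s=0\}$ is then a graph $\zeta=\zeta_s(y',y'')$ on which $\partial_zG^s\ne0$, and $\zeta_s\to\zeta_0$ in the $C^2$ sense.

The difference $f-f_m$ lies in the ideal $(x_{m+1}^n,\dots,x_{n-1}^n)$. In our chart it is therefore $\mathcal O(s^n)$, together with its derivatives. So, on the graph,
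\[
\phi^s=f_m(y')+s^{\,n-m-1/2}\big(y_m\zeta_s(y',y'')+\mathcal O(s^{1/2})\big).
\]
The exponent $n-m-1/2$ is positive, and the expression in brackets tends to $y_m\zeta_0(y'')$, where $y_m>0$. By Lemma \ref{LemScales}, each pair gives a critical point of $\phi^s$ on $\{G^s=0\}$ whose index is the sum of the two indices. The $m$-th chart thus contributes at least
\[
P_md^m\cdot Q_jK^{j+1}-o(d^n)=2^{-j-1}Q_jP_m\,d^n-o(d^n).
\]
If $m<m'$, then $x_{m'}$ tends to $0$ at the points of the $m$-th chart, and to a positive limit at those of the $m'$-th chart. So all these points are distinct for small $s$.

Fix such an $s$, and put
\[
F=(G^s)^2+\delta\phi^s,
\]
a polynomial of degree at most $d$. Near each point found above, $G^s$ can be taken as one of the local coordinates. Lemma \ref{LemScales}, with the square of this coordinate as the first function, shows that for small $\delta>0$ the polynomial $F$ has a critical point nearby, of the same index. Summing over $m$ completes the proof.
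\end{proof}

\section{From critical points to Betti numbers}\label{SecBetti}

\subsection{The function \texorpdfstring{$\rho$}{rho}}

By Lemma \ref{LemReplicate}(3), the function $\rho$ is concave on the rational points of $[0,1]$, with values in $[-\log2,0]$. It is therefore locally Lipschitz in $(0,1)$, and extends to a continuous concave function there. Replacing $f$ by $-f$ shows that $\rho(\alpha)=\rho(1-\alpha)$.

Only the average index of a set of critical points matters for $\rho$.

\begin{lemma}\label{LemAverage}
Let $f$ be a polynomial of degree at most $D$ in $k$ variables, and choose $\mu\ge1$ of its critical points, of average index $\alpha k$. For $q\ge1$, the polynomial
\[
f(x^{(1)})+\dots+f(x^{(\mu q)})
\]
in $n_1=\mu qk$ variables has at least $\mu^{\mu q}(\mu q+1)^{-\mu}$ critical points of index $\alpha n_1$ on a single level set. In particular, $\rho(\alpha)\ge\frac1k\log(\mu/D^k)$.
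\end{lemma}

\begin{proof}
Consider the tuples $(x^{(1)},\dots,x^{(\mu q)})$ in which each chosen point occurs exactly $q$ times. They all have the same value and the same index $\alpha n_1$. Their number is the largest of at most $(\mu q+1)^\mu$ multinomial coefficients whose sum is $\mu^{\mu q}$. For the last assertion, let $q\to\infty$.
\end{proof}

\subsection{Finding cycles}

\begin{proposition}\label{PropCycles}
Let $f$ be a polynomial of degree at most $d_0$ in $k$ variables, with $\mu\ge1$ critical points of index $\alpha k$, and put $r=\mu^{1/k}/d_0$. Let $\eps,\eta\in(0,1)$. There exists $N$ such that
\[
B^n_i(d)\ge\big((1-\eps)\,4^{-\eta}\,r\,d\big)^n
\]
whenever $n,d\ge N$ and $(1-\eta)\alpha n\le i\le(1-\eta)\alpha n+\eta n-2$.
\end{proposition}

\begin{proof}
We place many critical points of index $i$ on one level of a polynomial of fixed degree. We then extract a hypersurface with large $b_i$ from a nearby level, and replicate it.

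\emph{Step 1.} Apply Lemma \ref{LemReplicate}(1) to $f$ with a large $m$. Add a small positive multiple of $\sum x_j^D$, where $D$ is the least even integer greater than $md_0$, and then a small generic linear form. After renaming $f$ and $\mu$, we have a Morse polynomial $f$ of even degree $D\ge4$, tending to $+\infty$ at infinity, with $\mu$ critical points of index $\alpha k$ and
\[
(1-\eps/2)\,r\le r':=\mu^{1/k}/D\le1 .
\]
These data do not depend on $n$ or $d$.

\emph{Step 2.} Let $n_1$ be the largest multiple of $\mu k$ not exceeding $(1-\eta)n$, and put $n_2=n-2-n_1$. The hypothesis on $i$ gives $0\le i-\alpha n_1\le n_2$. To the polynomial of Lemma \ref{LemAverage}, add $T_D(y_1)+\dots+T_D(y_{n_2})$. The result is a Morse polynomial $g$ of degree $D$ on $\R^{n-2}$, tending to $+\infty$ at infinity.

The polynomial $T_D$ has $D/2$ minima of value $-1$ and $D/2-1\ge D/4$ maxima of value $1$. Place the first $i-\alpha n_1$ variables $y_j$ at maxima and the others at minima. We obtain $M$ critical points of $g$ of index $i$, with a common value $v$, where
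\[
M\ge\frac{(r'D)^{n_1}}{(n+1)^\mu}\,(D/4)^{n_2}\ge\frac{c}{(n+1)^\mu}\,(4^{-\eta}r'D)^n
\]
and $c>0$ does not depend on $n$.

\emph{Step 3.} Choose $\delta>0$ such that $v$ is the only critical value of $g$ in $[v-\delta,v+\delta]$, and put $\Omega_\pm=\{g\le v\pm\delta\}$. By Morse theory, $\dim H_i(\Omega_+,\Omega_-)\ge M$. Hence
\[
b_i(\Omega_+)+b_{i-1}(\Omega_-)\ge M .
\]
So one of the two sets, say $\Omega=\{h\le0\}$ with $h=g-v\mp\delta$, satisfies $b_i(\Omega)+b_{i-1}(\Omega)\ge M/2$. Take $A>-\min h$, and consider the polynomial
\[
H(x,z_1,z_2)=h(x)+A(z_1^2+z_2^2-1)^2
\]
of degree $D$ on $\R^n$. The compact set $W=\{H\le0\}$ does not meet $\{z_1=z_2=0\}$. Using $z_1^2+z_2^2-1$ and the polar angle as coordinates, we see that $0$ is a regular value of $H$ and that $W$ retracts by deformation onto $\Omega\times S^1$. Thus $b_i(W)\ge M/2$.

The map $H_i(\partial W)\to H_i(W)$ is onto. For $i\ge1$ this follows from the Mayer--Vietoris sequence of $W$ and the closure of its complement in $\R^n$, and for $i=0$ it is clear. So the compact smooth hypersurface $Y=\{H=0\}$ has $b_i(Y)\ge M/2$.

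\emph{Step 4.} Rescale the variables so that $Y\subset(-1,1)^n$, and put $m'=\lfloor d/D\rfloor$. The zero set of $H\circ\mathbf T_{m'}$ in $\R^n$ is regular, and it consists of $(m')^n$ disjoint copies of $Y$. Homogenize this polynomial to degree $d$, and perturb it slightly so that it defines a smooth hypersurface $X\subset\PP^n$. The copies of $Y$ persist as unions of connected components of $\R X$. Therefore
\[
b_i(\R X)\ge\frac M2\,\lfloor d/D\rfloor^n,
\]
which gives the required bound for large $n$ and $d$.
\end{proof}

\subsection{The growth rate}

\begin{proposition}\label{PropLower}
Let $J\subset(0,1)$ be compact and let $\eps>0$. There exists $N$ such that $B^n_i(d)\ge(e^{\rho(i/n)-\eps}d)^n$ whenever $n,d\ge N$ and $i/n\in J$.
\end{proposition}

\begin{proof}
For small $\eta>0$, the open intervals
\[
I(\alpha)=\big((1-\eta)\alpha,\ (1-\eta)\alpha+\eta/2\big),\qquad \alpha\in(0,1)\text{ rational},
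\]
cover $J$, and each point of $I(\alpha)$ is within $\eta$ of $\alpha$. Take $\eta$ so small that $\eta\log4<\eps/4$, and that $|\rho(\alpha')-\rho(\alpha)|<\eps/4$ whenever $\alpha'\in J$ and $|\alpha'-\alpha|\le\eta$. Choose a finite subcover. For each $\alpha$ occurring in it, the definition of $\rho$ provides a polynomial as in Proposition \ref{PropCycles} with $\log r>\rho(\alpha)-\eps/4$. It remains to apply that proposition to these finitely many polynomials, with $1-e^{-\eps/4}$ in place of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmRate}]
The properties of $\rho$ were established above, and Proposition \ref{PropLower} gives the lower bound on $\beta^n_{i_n}$. Since $\gamma^n_i\le e^{n\rho(i/n)}$ and $\rho$ is continuous, it is enough to prove that $\beta^n_i\le2\gamma^n_i$.

Let $X$ be smooth of degree $d$. Choose a hyperplane at infinity transverse to $X$, and let $Y=\{f=0\}\subset\R^n$ be the affine part of $\R X$. The Gysin sequence, together with \eqref{EqSmith} for the section at infinity, gives $b_i(\R X)\le b_i(Y)+\mathcal O(d^{n-1})$. The Mayer--Vietoris sequence gives
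\[
b_i(Y)\le b_i(\{f<0\})+b_i(\{f>0\}).
\]
The homology of the semialgebraic set $\{f<0\}$ is carried by a compact subset $Z$. Let $2e\in\{d+1,d+2\}$, and put $\tilde f=f+\delta(1+|x|^2)^e+\ell$, where $\delta>0$ is small and $\ell$ is a much smaller generic affine function. Then $\tilde f$ is a proper Morse function, bounded below, and $Z\subset\{\tilde f\le0\}\subset\{f<0\}$. Hence
\[
b_i(\{f<0\})\le b_i(\{\tilde f\le0\})\le c_i(\tilde f)\le\gamma^n_i(d+2)^n .
\]
The same holds for $-f$, and the claim follows.
\end{proof}

\section{Large Betti numbers far from the middle degree}\label{SecLarge}

\subsection{Iterating the construction}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
It suffices to show that $\rho(\alpha_0)=0$. Indeed, $\rho$ is symmetric, concave and nonpositive, so it then vanishes on $[\alpha_0,1-\alpha_0]$, and Proposition \ref{PropLower} applies.

By Lemmas \ref{LemReplicate}(2) and \ref{LemPlane}, the polynomial
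\[
R_k=\Big(\frac{1+t}2\Big)^{\lceil k/2\rceil}
\]
is $k$-admissible. The corresponding polynomials \eqref{EqQ} satisfy $Q_{l-1}(1)=1$ and
\begin{equation}\label{EqMeanQ}
Q_{l-1}'(1)=\frac1l\sum_{k=0}^{l-1}\lceil k/2\rceil=\frac{\lfloor l^2/4\rfloor}l=
\begin{cases}
l/4&\text{if $l$ is even,}\\
l/4-1/(4l)&\text{if $l$ is odd.}
\end{cases}
\end{equation}
Define $P_0=1$ and $P_n=\sum_{l=1}^n2^{-l}Q_{l-1}P_{n-l}$. By the Doubling Theorem and induction, $P_n$ is $n$-admissible. Expanding the recursion gives
\[
P_n=2^{-n}\sum_{l_1+\dots+l_r=n}Q_{l_1-1}\cdots Q_{l_r-1},
\]
where the sum runs over the $2^{n-1}$ compositions of $n\geq1$. Hence $P_n(1)=1/2$. Moreover, the average index $P_n'(1)/P_n(1)$ is the expectation of $\sum_jQ'_{l_j-1}(1)$ for a uniformly random composition.

Such a composition is obtained by cutting each of the $n-1$ gaps of $\{1,\dots,n\}$ independently with probability $1/2$. The expected number of parts equal to $l$ is therefore $E_l=(n-l+3)2^{-l-1}$ for $l<n$, and $E_n=2^{1-n}$. By \eqref{EqMeanQ} and dominated convergence,
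\[
\alpha_n:=\frac{P_n'(1)}{nP_n(1)}=\frac14-\frac1{4n}\sum_{\substack{l\le n\\ l\text{ odd}}}\frac{E_l}l\ \longrightarrow\ \frac14-\frac18\sum_{l\text{ odd}}\frac{2^{-l}}l=\frac14-\frac{\log3}{16}=\alpha_0 .
\]
Fix a large $n$. As $d\to\infty$, there are polynomials of degree at most $d$ in $n$ variables with a set of $(1/2+o(1))d^n$ critical points of average index $(\alpha_n+o(1))n$. Lemma \ref{LemAverage} and the continuity of $\rho$ give $\rho(\alpha_n)\ge-(\log2)/n$. Letting $n\to\infty$, we get $\rho(\alpha_0)=0$.
\end{proof}

\subsection{Comparison with combinatorial patchworking}

Let $X$ be the $T$-hypersurface given by a convex triangulation $\tau$ of the simplex $S^n_d=\{x\in\R^n_{\geq0}:\sum x_j\le d\}$ and by signs $\epsilon_v$ at its vertices. Choose a lattice point $O\notin S^n_d$ lying on no hyperplane spanned by an $(n-1)$-simplex of $\tau$. For an $n$-simplex $\sigma\in\tau$, let $V^-(\sigma)$ be the set of vertices at which the barycentric coordinate of $O$ is negative. We use the following results of Itenberg and Shustin \cite{IS}, in the form recalled in \cite[Section 2]{De}.

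\begin{thm}[Itenberg, Shustin]\label{ThmIS}
Let $F$ be a patchworking polynomial for these data, with sufficiently small parameter.
\begin{enumerate}
\item The gradient of $x^{-O}F$ has only nondegenerate zeros in $(\R^*)^n$. They correspond bijectively to the pairs $(\sigma,s)$, with $\sigma\in\tau$ an $n$-simplex and $s\in\{\pm1\}^n$, such that $\epsilon_vs^v$ takes one value on $V^-(\sigma)$ and the opposite value on the other vertices of $\sigma$. The index is $|V^-(\sigma)|$ if the critical value is positive, and $n-|V^-(\sigma)|$ if it is negative.
\item If $c_j^+$ and $c_j^-$ count those of index $j$ with positive and negative value respectively, then $b_i(\R X)\le c^+_{i+1}+c^-_{n-i-1}+\mathcal O(d^{n-1})$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{ThmT}]
Let $\Gamma_\sigma$ be the quotient of $\Z^{n+1}$ by the lattice spanned by the vectors $(v,1)$, where $v$ runs over the vertices of $\sigma$. Let $\Gamma_\sigma[2]$ be its subgroup of elements of order at most $2$. The group $\Gamma_\sigma$ is isomorphic to the quotient of $\Z^n$ by the edge vectors of $\sigma$. So the vectors $s$ paired with $\sigma$ in Theorem \ref{ThmIS}, if there are any, form a coset of $\operatorname{Hom}(\Gamma_\sigma,\{\pm1\})$. This group has order $|\Gamma_\sigma[2]|$. Therefore
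\begin{equation}\label{EqTbound}
b_i(\R X)\le\sum_{|V^-(\sigma)|=i+1}|\Gamma_\sigma[2]|+\mathcal O(d^{n-1}).
\end{equation}

Each element of $\Gamma_\sigma$ has a unique representative $\sum\lambda_v(v,1)$ with $\lambda_v\in(0,1]$ for $v\in V^-(\sigma)$ and $\lambda_v\in[0,1)$ otherwise. Call the integer $\sum\lambda_v$ its \emph{height}. Let $h_p$ be the number of elements of height $p$, summed over all $\sigma$.

We evaluate $h_p$ by the standard half-open decomposition (see \cite{KV}). Remove from each $\sigma$ the facets opposite to the vertices in $V^-(\sigma)$. What remains is the set of points that enter the interior of $\sigma$ when moved slightly towards $O$. These sets are disjoint, and their union $S$ lies between $S^n_d$ and its interior. Counting lattice points in the cones over them gives
\[
\frac{\sum_ph_pt^p}{(1-t)^{n+1}}=\sum_{k\ge1}|kS\cap\Z^n|\,t^k .
\]
For fixed $k$ we have $|kS\cap\Z^n|=k^nd^n/n!+\mathcal O(d^{n-1})$. The generating function of the Eulerian numbers now yields $h_p=a^n_{p-1}d^n+\mathcal O(d^{n-1})$.

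Suppose that $|V^-(\sigma)|=i+1$. On $\Gamma_\sigma[2]$, each coordinate $\lambda_v$ modulo $1$ is either identically zero or equidistributed on $\{0,1/2\}$. So the average of $\lambda_v$ is at most $1/4$ for $v\notin V^-(\sigma)$, and the average height is at most
\[
m=(i+1)+\frac{n-i}4 .
\]
By Markov's inequality, at least a fraction $1/(m+1)$ of the elements of $\Gamma_\sigma[2]$ have height less than $m+1$. The sum in \eqref{EqTbound} is thus at most
\[
(m+1)\sum_{p<m+1}h_p\le(m+1)\Pr(S_n\le m+1)\,d^n+\mathcal O(d^{n-1}).
\]
Since $m+1=n/2-(n-3i-8)/4$, the theorem follows from \eqref{EqTail}.
\end{proof}

\section{Some numerical values}\label{SecExplicit}

The table compares limits superior of $n$-th roots, as $n\to\infty$ and $i/n\to\alpha$. Its rows come from \eqref{EqTail}, Theorem \ref{ThmT} and Theorem \ref{ThmMain} respectively.
\begin{center}
\begin{tabular}{l|ccc}
$\alpha$&$0.2$&$0.25$&$0.3$\\ \hline
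Hodge coefficient $a^n_i$&$\le0.583$&$\le0.688$&$\le0.787$\\
best coefficient for $T$-hypersurfaces&$\le0.942$&$\le0.977$&$\le0.997$\\
best coefficient $\beta^n_i$&$1$&$1$&$1$
\end{tabular}
\end{center}

The first polynomials used in Section \ref{SecLarge} are
\[
Q_0=1,\qquad Q_1=\frac{1+t}2,\qquad Q_2=\frac{5+6t+t^2}{12},\qquad Q_3=\frac{(1+t)^2}4 .
\]
The polynomial $Q_2$ is the first to show the effect described in the introduction. It counts the critical points of a height function on a surface, and their average index is $2/3$, while the homology of a closed surface has average degree $1$.

\section{Conclusion}\label{SecConclusion}

By Theorem \ref{ThmRate} and Lemma \ref{LemAverage}, any single polynomial gives a lower bound for $\rho$, and hence for Betti numbers in all large dimensions. The constant $\alpha_0$ reflects our simple choice of the polynomials $R_k$. Any $k$-admissible polynomial with value $1$ at $t=1$ and a smaller average index would lower it.

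The main question left open is whether $\rho$ vanishes on all of $(0,1)$. A negative answer would be an exponential improvement of the Smith--Thom bound for Betti numbers of low degree. Theorem \ref{ThmT} gives such an improvement for $T$-hypersurfaces, but we know of none in general. In the range of Theorem \ref{ThmMain}, it would also be interesting to know whether $e^{-o(n)}$ can be replaced by a negative power of $n$.

\section*{Index of notation}
\begin{center}
\begin{tabular}{ll}
$B^n_i(d)$, $\beta^n_i$&maximal $i$-th Betti number in degree $d$, and its leading coefficient\\
$a^n_i$&leading coefficient of $h^{i,n-1-i}$\\
$c_i(f)$, $C(f)$&number of critical points of index $i$, and $\sum_ic_i(f)t^i$\\
$C_z(H)$&the same count for the coordinate $z$ on $\{H=0,\ \partial_zH\neq0\}$\\
$\gamma^n_i$, $\rho$&supremum of $c_i(f)/d^n$, and its exponential rate\\
$R_k$, $Q_j$, $P_n$&index polynomials of Sections \ref{SecConstruction} and \ref{SecLarge}
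\end{tabular}
\end{center}

\end{document}
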